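\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{mainthm*}{Main Theorem}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Bif}{\mathrm{Bif}}
\newcommand{\Mis}{\mathrm{Mis}}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\Tb}{T_{\mathrm{bif}}}
\newcommand{\mub}{\mu_{\mathrm{bif}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\jac}{Jac}

\title{Robust Misiurewicz bifurcations on $\P^k$ are maximal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

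\begin{abstract}
We determine where the postcritical set of an endomorphism of $\P^k$, $k\geq2$, can meet a repeller robustly, and we prove that all these parameters lie in the support of the bifurcation measure. Away from them, such intersections have measure zero and stability is equivalent to the continuity of the Julia set.
\end{abstract}

\maketitle

\section{Introduction and result}

For rational maps, stability is dense and equivalent to the continuity of the Julia set \cite{Lyu,MSS}. The bifurcation locus supports the current $\Tb=dd^cL$, where $L$ is the Lyapunov exponent \cite{DM}, and the powers of this current single out smaller and smaller sets of stronger bifurcations \cite{BB}.

Berteloot, Bianchi and Dupont \cite{BBD} built a stability theory on $\P^k$, in which $L$ is the sum of the exponents of the equilibrium measure $\mu_f$, the Julia set is $J_f=\supp\mu_f$, and $\Bif=\supp\Tb$. Bianchi and Taflin \cite{BT} showed that the one-dimensional picture then breaks down: in the elementary Desboves family, $J_f$ is continuous and every parameter bifurcates. Dujardin \cite{Duj} found open sets of bifurcations in the space $\Hh$ of all endomorphisms of $\P^k$ of degree $d$, and asked how widespread they are. Further open sets were found near product maps \cite{Taf} and near Latt\`es maps of large degree \cite{Bie}.

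Let $N=\dim\Hh-\dim\mathrm{PGL}_{k+1}$. The top power $\mub:=\Tb^N$ is the pull-back to $\Hh$ of the \emph{bifurcation measure}, and its support is the set of \emph{maximal} bifurcations. Astorg and Bianchi \cite{AB} proved that all bifurcations are maximal in certain families of skew products. Gauthier, Taflin and Vigny \cite{GTV} constructed an open set of maximal bifurcations in $\Hh$; see also \cite{GT}. These open subsets of $\Hh$ all come from specially designed maps, and all lie in the following set. We write $C_f$ for the critical set and use hats for objects in $\Hh\times\P^k$.

\begin{defi}
A map $f$ belongs to $\Mis$ if there are a uniformly expanding invariant compact set $K\subset J_f$, a point $z\in K$, and a germ of hypersurface $\{v=0\}\subset\hat f^n(\hat C)$ through $(f,z)$, $n\geq1$, which does not contain the graph of the continuation of $z$.

A map $f$ is \emph{thick} if $J_f$ carries an ergodic measure $\nu$ whose entropy and smallest Lyapunov exponent satisfy $h(\nu)>2\chi_{\min}(\nu)>0$.
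\end{defi}

By Ruelle's inequality, no rational map of $\P^1$ is thick. We prove that thickness is exactly what makes intersections robust, and that robust intersections are always maximal.

\begin{mainthm*}
Let $k\geq2$ and $d\geq2$. The following three subsets of $\Hh$ coincide:
\begin{enumerate}
\item[(a)] the closure of the interior of $\Mis$;
\item[(b)] the support of the Lebesgue measure restricted to $\Mis$;
\item[(c)] the closure of the set of thick maps in $\Bif$.
\end{enumerate}
This set $\Rr$ has the following properties:
\begin{enumerate}
\item $\Rr$ is contained in $\supp\mub$;
\item if $J_f$ depends continuously on $f$ in an open set $U$, then $\Bif\cap U\subset\Rr$.
\end{enumerate}
\end{mainthm*}

In particular, the open sets of \cite{Duj,Taf,Bie} consist of maximal bifurcations. Since $\mu_f$ has entropy $k\log d$, the stratification by the powers of $\Tb$ collapses on an explicit region.

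\begin{cor}
Assume that $\chi_{\min}(\mu_f)<\frac k2\log d$, which holds on the open set $\{L<\frac{k^2}2\log d\}$. If $f\in\Bif$, then $f$ lies in the closure of the interior of $\supp\mub$.
\end{cor}

This applies to Latt\`es maps of every degree. It also applies to elementary Desboves maps, which have degree $4$ and inherit the exponent $\log2$ from their Latt\`es factor.

Stability implies the continuity of $J_f$ \cite{BBD}. Assertion (2) therefore shows that, in $\Hh$, the first phenomenon of \cite{BT} cannot occur without the second.

\begin{cor}
Let $U\subset\Hh$ be an open set in which stability is dense. Then $U$ is stable if and only if $J_f$ is continuous on $U$.
\end{cor}

We do not decide whether every open subset of $\Bif$ meets $\Rr$. An open set that does not would meet $\Mis$ in a null set.

The theorem is modelled on the dimension dichotomy for homoclinic tangencies of Palis--Takens \cite{PT} and Moreira--Yoccoz \cite{MY}, and is related to Berger's conjecture on blenders (see \cite{Bie2}). Here only finitely many parameters are available, so local perturbations are replaced by a rigidity argument. That argument combines Sullivan's principle that non-discreteness forces rigidity \cite{Sul}, the near overlaps used in \cite{FHOR}, and the independence of multipliers due to Gorbovickis and Taflin \cite{GoT}. Playing rigidity of multipliers against the absence of bifurcations goes back to \cite{GTV}. Blenders are due to Bonatti and D\'\i az \cite{BoD}. We create them from a nearly neutral cycle, as in \cite{Duj,Taf}, after a renormalization in the spirit of \cite{McM}; compare also \cite{LT}.

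Section \ref{s_sys} sets up systems of inverse branches and lists, in Theorem \ref{teo_gen}, the generic properties we use. Section \ref{s_thick} extracts one such system from each of the hypotheses of the Main Theorem. Section \ref{s_over} contains the rigidity argument, Section \ref{s_blend} the construction of blenders, and Section \ref{s_max} the end of the proof. Theorem \ref{teo_gen} is proved in the appendix.

\section{Systems of inverse branches}\label{s_sys}

We use the maximum norm on $\C^k$, write $z=(x,y)\in\C\times\C^{k-1}$, and set $P(x,y)=(x,0)$. A \emph{branch} is a local inverse of an iterate of $f$, and $\PC=\bigcup_{n\geq1}f^n(C_f)$. A \emph{fold} is a point where a map reads $(\zeta,\eta)\mapsto(\zeta^2,\eta)$ in local coordinates. Recall that $J_f$ is totally invariant, lower semicontinuous in $f$, and locally contained in no proper analytic set \cite{DS}. Parameters are denoted by $\lam$ and often omitted.

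\begin{teo}\label{teo_gen}
There are a countable union $\Zz\subset\Hh$ of proper algebraic subsets and a countable union $\Ee\supset\Zz$ of real submanifolds of real codimension at least $2$ such that every $f\notin\Zz$ satisfies the following.
\begin{enumerate}
\item[(G1)] $C_f$ is irreducible, its generic point is a fold, and $f^n(C_f)\neq C_f$ for $n\geq1$. The preimages of every point equidistribute towards $\mu_f$.
\item[(G2)] No periodic point lies in $\PC$. The $k$ eigenvalues of any cycle are multiplicatively independent, and have independent differentials on $\Hh$.
\item[(G3)] The same independence holds for $N$ eigenvalues taken from $N$ distinct cycles of periods at least $5$.
\item[(G4)] Let $e\neq0$ be a tangent vector at $z\notin\PC$, and $\varphi$ a non-constant holomorphic function on a ball $W$ meeting $J_f$. Then some branch $g$ at $z$ satisfies $g(z)\in W$ and $d(\varphi\circ g)_ze\neq0$.
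\end{enumerate}
If $f\notin\Ee$, then moreover:
\begin{enumerate}
\item[(G5)] Some repelling cycle in $J_f$ has eigenvalues with pairwise distinct moduli.
\end{enumerate}
\end{teo}

The set $\Bif\setminus\Ee$ is dense in $\Bif$. Indeed, in a given direction almost every complex line meets $\Ee$ in a countable set, and the slices of $\Tb$ have no atoms since $L$ is continuous.

A \emph{system} is a finite set of branches $G_i$, defined near the closure of a polydisc $B$ that meets $J_f$, with disjoint images contained in a polydisc $B'\Subset B$. For a word $w=i_1\cdots i_n$ we set $G_w=G_{i_1}\circ\dots\circ G_{i_n}$. The limit set $\Lambda$ lies in $J_f$ and its orbit is uniformly expanding. A system persists under perturbation. We identify a point $z\in\Lambda$ with its itinerary and with its holomorphic continuation $z(\lam)$. A \emph{cylinder} is a set $G_w(\Lambda)$.

\begin{defi}
Set $\psi_w=x\circ G_w$, $\alpha_w=\partial_x\psi_w(0)$ and $s_w=|\alpha_w|$. A system $G_0,\dots,G_m$ is \emph{dominated} if $G_0(0)=0$, $\psi_0=ax$ for a constant $a$, $x\not\equiv0$ on $\Lambda$, and
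\begin{equation}\label{eq_dom}
\|DG_w-\alpha_wP\|\leq s_w/10\quad\text{on $B$, for every non-empty word }w.
\end{equation}
It is \emph{thick} if $\sum_{|w|=n}s_w^2\geq\kappa^n$ for some $\kappa>1$ and all large $n$.
\end{defi}

In a family, the coordinates may depend holomorphically on $\lam$.

\begin{lemma}\label{l_flat}
Given $B'\Subset B$, the following holds for small $\eta>0$. If $\|DG_i-\alpha'_iP\|\leq\eta|\alpha_i'|$ on $B$ for some constants $\alpha'_i\neq0$, then \eqref{eq_dom} holds and $s_w\geq\prod_j(1-2\eta)|\alpha'_{i_j}|$.
\end{lemma}

\begin{proof}
From $d\psi_{wi}=(d\psi_w\circ G_i)DG_i$ we get by induction
\[
\|\partial_y\psi_w\|\leq2\eta|\partial_x\psi_w|,\qquad \partial_x\psi_{wi}=\alpha_i'(\partial_x\psi_w\circ G_i)(1+u)\quad\text{with }|u|\leq2\eta.
\]
Restriction from $B$ to $B'$ contracts the oscillation of holomorphic functions by a definite factor. Hence $\log\partial_x\psi_w$ has oscillation $O(\eta)$, uniformly in $w$. Finally, $DG_{iw}=(DG_i\circ G_w)DG_w$ gives $\|D(y\circ G_w)\|\leq2\eta\|d\psi_w\|$ by induction.
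\end{proof}

Dominated systems have the following properties, locally uniformly in $\lam$.
\begin{enumerate}
\item[(D1)] We have $\frac12\leq s_{ww'}/(s_ws_{w'})\leq2$. At its fixed point, $G_w$ has a simple eigenvalue $a_w$ of largest modulus, and $|a_w|^j\asymp s_{w^j}$.
\item[(D2)] $\|G_0^nz-G_0^nz'\|\leq|a|^n\max(|x(z)-x(z')|,10^{-n}\|z-z'\|)$.
\item[(D3)] There is $z_+\in\Lambda$ with $\|z_+\|=|x(z_+)|>0$. Thus $|\psi_w(z_+)-\psi_w(0)|\asymp s_w$.
\end{enumerate}
The first two follow from \eqref{eq_dom}. For the third, take $z_+=G_0^nz$ with $x(z)\neq0$ and $n$ large.

A holomorphic function $v(\lam,z)$ is \emph{vertical} if $\|d_zv-\gamma\,dx\|\leq|\gamma|/4$ on $B$ for some $\gamma(\lam)\neq0$. By \eqref{eq_dom}, we then have $\partial_x(v\circ G_w)\neq0$, and $v(G_wz_+)\neq v(G_w0)$. So $v(\lam,\cdot)$ is constant on no cylinder. Since $a^{-n}G_0^n$ converges to $x$ times the dominant eigenvector of $DG_0(0)$, there are non-vanishing holomorphic functions $\gamma_{w,n}(\lam)$ such that
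\begin{equation}\label{eq_incl}
\big(v\circ G_w\circ G_0^n-v(G_w0)\big)/\gamma_{w,n}\longrightarrow x\quad\text{as $n\to\infty$, uniformly in }w.
\end{equation}

\section{Thick systems}\label{s_thick}

We write $\|g\|_B=\sup_B\|Dg\|$.

\begin{defi}
A map is \emph{divergent} if it has a periodic point $p$ with the following property. For every neighbourhood $O$ of $p$ there are balls $B_0'\Subset B_0$, a ball $W\subset B_0$ meeting $J_f$, and a constant $C$ such that $\sum\|g\|_{B_0}^2$ is unbounded over the finite families of branches $g\colon B_0\to O$ which satisfy $\|g\|_{B_0}\leq C\|g\|_{B'_0}$ and have pairwise disjoint images $g(W)$.

We denote by $\Dd$ the set of divergent maps in $\Bif\setminus\Ee$.
\end{defi}

Let $f\notin\Ee$. By (G2) and (G5), there is a repelling periodic point $r\in J_f$ with linearizing coordinates on a polydisc $B$, depending holomorphically on $\lam$. In them, the branch fixing $r=0$ is
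\[
A=\mathrm{diag}(a_1,\dots,a_k),\qquad 1>|a_1|>|a_j|\quad(j\geq2).
\]
A branch defined near $r$ becomes defined on $B$ after composition with a power of $A$. The next proof follows the idea of \cite{AMS} for producing proximal matrices.

\begin{prop}\label{p_sys}
If $f\notin\Ee$ is divergent, there is a thick dominated system on $B$ in which $G_0$ is a power of $A$. Moreover, $f$ is thick.
\end{prop}

\begin{proof}
Fix a ball $W_1\Subset B\setminus\{x=0\}$ meeting $J_f$. By (G2) and (G4) there are branches $h_1,\dots,h_k$ with values in $W_1$, defined near the closure of a neighbourhood $O$ of $p$, such that the forms $d(x\circ h_i)$ are independent on $\overline O$. Consider the families of branches associated with $O$. For each $g$, some $h_i$ satisfies $\|x\circ h_i\circ g\|_{B_0'}\geq c\|g\|_{B_0}$. Passing to subfamilies, we may assume that this is always the same branch $h$.

Up to additive constants, the functions $x\circ h\circ g/\|g\|_{B_0}$ lie in a compact set of non-constant functions on $B_0$. By (G4) at $r$ and compactness, we can choose $h'\colon B\to W$ in a fixed finite set of branches so that $G=h\circ g\circ h'$ satisfies
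\[
|b|\geq c'\|g\|_{B_0},\qquad\|G\|_B\leq C'\|g\|_{B_0},\qquad\text{where }b:=\partial_x(x\circ G)(0).
\]
As $n\to\infty$ we have $D(A^nGA^n)=a_1^{2n}b\,(P+o(1))$ on $B$, uniformly in $g$. Fix $n$ so that Lemma \ref{l_flat} applies with $B'=\frac12B$, and then a family for which $\sum|a_1^{2n}b|^2>4$. The maps $A^nGA^n$ have disjoint images, on which $x$ is bounded away from $0$. Together with a large power of $A$, they form the required system.

Give the words of a large length $n$ the probabilities $p_w=s_w^2/Z$, where $Z=\sum s_w^2>4$. The Bernoulli measure has entropy $\log Z-2\sum p_w\log s_w$. By (D1), its smallest exponent is at most $\log2-\sum p_w\log s_w$. Passing to the associated $f$-invariant measure divides both numbers by the mean return time. So $f$ is thick.
\end{proof}

The next lemma is a version of Katok's horseshoe construction \cite{Kat}.

\begin{lemma}\label{l_katok}
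Let $\nu$ be an ergodic measure on $J_f$ with entropy $h>0$ and smallest exponent $\chi>0$, and let $\eps>0$. There is a system of at least $e^{T(h-\eps)}$ branches of some $f^T$ such that $\|DG_w\|\geq c\,e^{-|w|T(\chi+\eps)}$ for all $w$ and all maps close to $f$.
\end{lemma}

\begin{proof}
Where $\|(Df)^{-1}\|=t$, the local inverse of $f$ is defined on a ball of radius $\gtrsim t^{-2}$ and has second derivative $O(t^3)$. Since $\log t$ is integrable, Pesin charts of tempered size exist along almost every backward orbit. In them, $f^{-1}$ is a contraction, $C^1$-close to a block diagonal linear map whose first block corresponds to $\chi$. Let $\mathcal K$ be the cone of vectors whose first block component dominates. Given $\delta>0$, we may assume that $Df^{-1}$ maps $\mathcal K$ into a fixed narrower cone and multiplies this component by at least $e^{-\chi-\delta}$.

Choose a set $Y$ of positive measure in the natural extension on which the base points, the charts and their sizes are almost constant. By the Brin--Katok theorem, we may assume that the Bowen balls of some small radius and of large length $T$ centred in $Y$ have measure at most $e^{-T(h-\delta)}$. For infinitely many $T$, the points of $Y$ returning to $Y$ at time $T$ have measure bounded below. Each of them gives a branch of $f^{-T}$ which maps a fixed small polydisc into its half, with image inside such a Bowen ball. So there are $\gtrsim e^{T(h-\delta)}$ distinct branches. In one fixed chart they map $\mathcal K$ strictly into itself and multiply the first component by more than $e^{-T(\chi+2\delta)}$. These conditions are open.
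\end{proof}

To treat general repellers, we use \emph{graph systems}. Such a system consists of finitely many balls $B_j'\Subset B_j$ meeting $J_f$ and finitely many contracting branches $B_j\to B_i'$ of one iterate $f^T$, defined near the closures, which form a strongly connected graph. Let $Z_n=\sum\|g\|^2_{B_j}$, where $g\colon B_j\to B_i$ runs over the distinct compositions of $n$ of these branches. The sequence $Z_n$ is submultiplicative. The system of Lemma \ref{l_katok} is an example with one vertex.

\begin{lemma}\label{l_div}
Let $f\notin\Zz$ have a graph system with $Z_n\geq1$ for all $n$. If $Z_n\to\infty$, or if $C_f$ meets $J_f$, then $f$ is divergent.
\end{lemma}

\begin{proof}
We have $Z_{n+1}\leq C_0\sum\|g\|_{B_j'}^2$, the sum being over length $n$. Also, $Z_{n+1}\geq Z_n/2$ for infinitely many $n$. For such $n$, the branches with $\|g\|^2_{B_j}\leq4C_0\|g\|^2_{B_j'}$ contribute at least $Z_n/(4C_0)$ to $Z_n$. We keep only those, and fix $i$ and $j$ by the pigeonhole principle. Let $p$ be the fixed point of a loop of the graph. Some branch maps $\overline{B_i}$ into any given neighbourhood of $p$, and composing with it only changes the constants.

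Distinct branches of the same length have disjoint images. This settles the case $Z_n\to\infty$. In the other case, the preimages of a point of $C_f\cap J_f$ are dense in $J_f$ and avoid the limit set. So there are a ball $W\subset B_j$ meeting $J_f$ and an integer $n_0$ such that $W$ misses the images of all compositions of length at least $n_0$. The sets $g(W)$ are then disjoint when the lengths are congruent modulo $n_0$, and the sum diverges over some congruence class.
\end{proof}

\begin{prop}\label{p_three}
\begin{enumerate}
\item Every thick map in $\Bif$ lies in $\overline\Dd$.
\item Lebesgue almost every map in $\Mis$ lies in $\Dd$.
\item If $J_f$ is continuous on an open set $U$, then $\Bif\cap U\subset\overline\Dd$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Lemma \ref{l_katok} gives a system with $Z_n\to\infty$ for all nearby maps. By submultiplicativity $Z_n\geq1$. Apply Lemma \ref{l_div} to the nearby maps of $\Bif\setminus\Ee$.

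(2) Let $z\in K$ be as in the definition of $\Mis$. Covering $K$ by small balls and taking $T$ large, we see that some iterate of $z$ lies in the limit set of a graph system. We pull $v$ back along the corresponding piece of orbit. Thus $\Mis$ is covered by countably many sets of the following form. Given a graph system over a parameter ball $U'$ and a holomorphic function $v$ on $U'\times B_i$ with postcritical zero set, $E$ is the set of zeros of those functions $\phi_z(\lam)=v(\lam,z(\lam))$, with $z$ in the limit set, which do not vanish identically.

Approximating $z$ by periodic points and using Hurwitz's theorem and (G2), we see that $E$ is accumulated by Misiurewicz parameters in the sense of \cite{BBD}. So $E\subset\Bif$. For $\lam\in E$ the critical set meets the Julia set. By Lemma \ref{l_div}, it remains to show that $E$ is null near any $\lam_0$ at which some $Z_n$ is less than $1$.

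Let $\ell_g$ be the supremum of $\|g\|_{B_j}$ over a small ball $U''$ around $\lam_0$. By submultiplicativity, the sum of the $\ell_g^2$ over length $n$ tends to $0$. At a zero of $\phi_z\not\equiv0$, there are a multi-index $\beta$ and an integer $M$ such that $\partial^\beta\phi_z=0$ and $\|d\,\partial^\beta\phi_z\|\geq1/M$. Fix $\beta$, $M$ and a compact subset of $U''$. If $z$ and $z'$ lie in the image of the same $g$, Cauchy's estimates show that $\partial^\beta\phi_z$ and $\partial^\beta\phi_{z'}$ differ by $O(\ell_g)$ in $C^1$ norm. Choose one such $z'$ for each $g$ of large length $n$. The zeros under consideration lie in the sets
\[
\{|\partial^\beta\phi_{z'}|\leq C\ell_g,\ \|d\,\partial^\beta\phi_{z'}\|\geq1/(2M)\},
\]
which have volume $O(\ell_g^2)$. So they form a null set.

(3) Let $U'\subset U$ be a ball meeting $\Bif$. In the variety of $n$-periodic points over $U'$, let $O_n$ be the open set of repelling points lying in the Julia set. If every $O_n$ were closed, it would be a trivial covering of $U'$, and $U'$ would be stable by \cite[Theorem 1.1]{BBD}. So some $O_n$ has a boundary point. By continuity of $J_f$, boundary points lie in the Julia set and are not repelling. Their parameters lie in $\Bif$, by the same theorem.

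The logarithm of the spectral radius of the inverse multiplier matrix is plurisubharmonic, negative on $O_n$ and zero on $\partial O_n$. By the maximum principle, $\partial O_n$ locally separates the normalization of our variety. It therefore has positive measure in a real hypersurface $\{|\rho|=1\}$, where $\rho$ is an eigenvalue. By (G2), at almost every such point the parameter is not in $\Ee$, $\rho$ is Diophantine, and the other eigenvalues have moduli larger than $1$ and multiplicatively independent. By Siegel's theorem, the periodic point $p\in J_f$ is then linearizable.

The branch $g$ fixing $p$ rotates $x$ and contracts $y$. It maps a small ball $B_0$ into itself, and $\|g^j\|_{B_0}\asymp1$. Take a ball $W\Subset B_0\setminus\{y=0\}$ meeting $J_f$. For large $n_0$ the sets $g^{jn_0}(W)$ are disjoint. So the map is divergent, and $U'$ meets $\Dd$.
\end{proof}

\section{Overlaps}\label{s_over}

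\begin{prop}\label{p_over}
Consider a thick dominated system over a connected submanifold $X\subset\Hh$ with $X\not\subset\Zz$. Assume either that $X$ has codimension at most $N-2$, or that it has codimension $N-1$ and $x(\Lambda)$ contains a disc for every $\lam$. Then there are $z,z'\in\Lambda$ such that $x(z(\lam))-x(z'(\lam))$ vanishes somewhere on $X$, but not identically.
\end{prop}

\begin{proof}
Suppose not. Fix $\lam_0\in X\setminus\Zz$ and a small ball $X'\Subset X$ around it. For $z_1,z_2,z_3\in\Lambda$ with $x(z_1)\not\equiv x(z_2)$, the function
\[
\frac{x(z_3)-x(z_1)}{x(z_2)-x(z_1)}
\]
is constant or omits $0$ and $1$. By Schottky's theorem, a bound on its modulus at $\lam_0$ gives a bound on compact sets, independent of the three points. The same holds for its inverse. We call this the \emph{three-point estimate}.

\smallskip
\emph{Step 1: two almost identical branches.} Fix $B'\Subset B''\Subset B$. We claim that for each $\eps>0$ there are words $u,u'$ such that
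\begin{equation}\label{eq_close}
\|G_u-G_{u'}\|\leq C\eps s_u\ \text{ on }X'\times B'',\qquad a_u(\lam_0)\neq a_{u'}(\lam_0),
\end{equation}
with $C$ independent of $\eps$.

Sort the words of length $n$ into $O(n)$ groups by the dyadic size $\sigma$ of $s_w(\lam_0)$. Sort each group by the square of side $\sigma$ containing $\psi_w(0)$ at $\lam_0$; there are $O(\sigma^{-2})$ squares. By thickness, one class has at least $\kappa^n/(Cn)$ words.

Let $w_0$ and $w$ be in this class. Apply the three-point estimate to $G_{w_0}0$, $G_{w_0}z_+$ and each of $G_w0$, $G_wz_+$. With (D3), it shows that $s_w\asymp s_{w_0}$ and that the functions $(\psi_w-\psi_{w_0}(0))/\alpha_{w_0}$ are uniformly bounded on a neighbourhood of $\overline{X'}$ times $B$. By Montel's theorem, some subclass with at least $\kappa^n/(C_\eps n)$ words satisfies $|\psi_w-\psi_{w'}|\leq\eps s_w$ on $X'\times B''$.

Choose $l=O(n)$ with $10^{-l}\leq\eps s_w$ on $X'$. By (D2), the words $u=0^lw$ satisfy the first condition in \eqref{eq_close}. The fixed points of the $G_u$ are distinct, exponentially many, and have periods $O(n)$. Two of them therefore lie on distinct cycles of periods at least $5$, and (G3) gives the second condition.

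\smallskip
\emph{Step 2: the two branches do not overlap exactly.} Suppose that $\psi_{pu}=\psi_{pu'}$ on $\Lambda$ at $\lam_0$ for all words $p$. By induction, $\psi_{u^j}=\psi_{u'^j}$ on $\Lambda$. Since $a_u$ is simple and dominant, $a_u^{-j}(\psi_{u^j}(z_+)-\psi_{u^j}(0))$ converges. The limit is non-zero by (D1) and (D3). The same holds for $u'$, so $(a_u/a_{u'})^j$ has a finite non-zero limit. Hence $a_u=a_{u'}$, a contradiction.

So there are $p$ and $z_0\in\Lambda$ such that $D:=\psi_{pu}-\psi_{pu'}$ does not vanish at $z_0$ for $\lam=\lam_0$. By our assumption, $D(z_0)$ vanishes nowhere on $X$. Set $s=s_{pu}$ and $t=|D(z_0)|/s$. By \eqref{eq_close} and Cauchy's estimates, $|D|$ and $\|dD\|$ are $O(\eps s)$ on $X'\times B'$. In particular, $0<t\leq C\eps$.

\smallskip
\emph{Step 3: all cylinders scale in the same way.} Let $w_1,w_2$ be words with $s_{w_1}(\lam_0)\asymp s_{w_2}(\lam_0)\asymp\delta$. Apply the previous steps with $\eps$ much smaller than $\min_{X'}s_{w_i}$, $i=1,2$. Choose a prefix $q$ of $z_0$ with $s_q(\lam_0)\asymp t(\lam_0)/\delta$. On $X'$, the points $z=G_{qw_i}0$ and $z'=G_{qw_i}z_+$ satisfy
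\[
|\psi_{pu}(z')-\psi_{pu}(z)|\asymp s\,s_qs_{w_i},\qquad|D(z)|=s\,s_q\big(t/s_q+O(\eps)\big).
\]
These two quantities are comparable at $\lam_0$. By the three-point estimate for $G_{pu}z$, $G_{pu}z'$ and $G_{pu'}z$, they are comparable on $X'$. Hence $s_{w_1}\asymp t/s_q\asymp s_{w_2}$ on $X'$, with constants independent of $\delta$. Taking $w_2=0^j$, we obtain for all words $w$ and all $\lam\in X'$
\begin{equation}\label{eq_theta}
s_w(\lam)\asymp s_w(\lam_0)^{\theta(\lam)},\qquad\text{where }\theta(\lam):=\frac{\log|a(\lam)|}{\log|a(\lam_0)|}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Applied to powers of $w$, \eqref{eq_theta} gives $\log|a_w|=\theta\log|a_w(\lam_0)|$. So the differentials of the $a_w$ along $X$ span a space of dimension at most $1$. By (G3), this dimension at $\lam_0$ is at least $N-\operatorname{codim}X$. This settles the first case. In the second case, it shows that the pluriharmonic function $\theta$ is not constant, so $\theta(\lam)>1$ for some $\lam\in X'$.

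The map $H\colon x(z(\lam_0))\mapsto x(z(\lam))$ is well defined and injective. Let $z,z'\in\Lambda$ satisfy $|x(z)-x(z')|=\delta>0$ at $\lam_0$, and let $w$ be a prefix of $z$ with $s_w(\lam_0)\asymp\delta$. For one $z''\in\{G_w0,G_wz_+\}$ we have $|x(z'')-x(z)|\asymp\delta$ at $\lam_0$. The three-point estimate then gives, at $\lam$,
\[
|x(z')-x(z)|\lesssim|x(z'')-x(z)|\lesssim s_w(\lam)\asymp\delta^{\theta(\lam)}.
\]
So $H$ is H\"older with exponent larger than $1$ on a disc. It is therefore constant there, a contradiction.
\end{proof}

The next lemma lets us impose a relation while avoiding $\Zz$.

\begin{lemma}\label{l_land}
Consider a dominated system and a vertical function $v$ over a connected manifold $X\not\subset\Zz$. Assume that $v(\lam,z(\lam))$ vanishes at $\lam_0$, but not identically, for some $z\in\Lambda$. Then there is $z'\in\Lambda$, whose itinerary contains every word, such that $v(\lam,z'(\lam))$ is not identically zero and its zero set contains a smooth connected hypersurface $X_1\not\subset\Zz$ close to $\lam_0$.
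\end{lemma}

\begin{proof}
Take a small disc $\Delta\subset X$ through $\lam_0$ on which $v(\lam,z(\lam))\not\equiv0$ and such that $\Delta\cap\Zz$ is countable. By Hurwitz's theorem, $v(\lam,z'(\lam))$ has an isolated zero in $\Delta$ for all $z'$ in a small cylinder around $z$. For fixed $\lam$, the set of $z'$ with $v(\lam,z'(\lam))=0$ is closed and contains no cylinder. By Baire's theorem, a generic $z'$ has no zero in $\Delta\cap\Zz$, and its itinerary contains every word. Take for $X_1$ a smooth piece of a component of the zero set through a point of $\Delta$.
\end{proof}

\section{Misiurewicz parameters and blenders}\label{s_blend}

We fix $f\in\Dd$ and keep the notation $r$, $B$, $A$ of Section \ref{s_thick}. We choose the following objects for $f$. They persist on an arbitrarily small ball $U$ around $f$.
\begin{itemize}
\item The thick dominated system of Proposition \ref{p_sys}.
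\item A system on $B$ made of $M>d^{(k-1)T}$ branches of some $f^T$, with limit set $\Lambda_1$. To get it, apply Lemma \ref{l_katok} to $\mu_f$, take all the words of a large length, and compose them on both sides with fixed branches from and to $B$. These exist by (G1) and (G2).
\item An integer $D$ with $|a_1|^{D}<\min|a_j|$, and finitely many branches $g\colon B\to B$ such that every non-constant polynomial $\Pi$ of degree at most $D$ satisfies $\partial_x(\Pi\circ g)(0)\neq0$ for one of them. These exist by (G4) and linear algebra.
\end{itemize}
The first lemma adapts an entropy argument of \cite{BBD}.

\begin{lemma}\label{l_vol}
Let $\Delta'\Subset\Delta\subset U$ be discs, and let $\Sigma_j\subset\Delta\times B$ be countably many analytic sets of dimension at most $k-1$. Then the graph over $\overline{\Delta'}$ of some $z\in\Lambda_1$ avoids all the $\Sigma_j$. In particular, $\Lambda_1(\lam)$ never lies in a hypersurface of $B$.
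\end{lemma}

\begin{proof}
Otherwise, by Baire's theorem, a single set $\Sigma$ meets all the graphs of a cylinder. Let $w$ be one of the $\gtrsim M^n$ words of length $n$ in this cylinder. The set $\hat G_w^{-1}(\Sigma)$ meets $\overline{\Delta'}\times\overline{B'}$. By Lelong's inequality, one of its components has volume bounded below in a slightly larger compact set.

The images of the $\hat G_w$ are disjoint. So the sum of these volumes is bounded by the integrals of $(\hat f^{nT})^*\omega^q$ over a fixed compact part of the $q$-dimensional components of $\Sigma$, where $q\leq k-1$ and $\omega$ is a product K\"ahler form. The forms $d^{-t}(\hat f^t)^*\omega$ have uniformly bounded local potentials. By the Chern--Levine--Nirenberg inequality we get $M^n\lesssim d^{(k-1)nT}$, a contradiction. For the last claim, take $\Sigma$ inside one fibre.
\end{proof}

Suppose that an iterate $F$ has a fold at $c$, and let $\{v=0\}$ be the local hypersurface of critical values, with $d_zv\neq0$. Let $G\colon B\to B$ be a branch with $v(\lam,G(0))=0$. Then the iterate $G^{-1}\circ F$ has a fold near $c$ which is mapped to $0$, and $v$ is replaced by $v\circ G$. We call this \emph{pushing the fold through $G$}.

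\begin{lemma}\label{l_fold}
For some $\lam_0\in U$, an iterate $F$ has a fold at a point $c\in B$ such that $F(c)=0$, the kernel of $DF(c)$ lies in the cone $\{\|y\|<|x|\}$, $\partial_xv(\lam_0,0)\neq0$, and $v(\cdot,0)\not\equiv0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a generic critical point.} If the graph of a holomorphic map over a ball avoids the postcritical set, the family is stable (\cite{BBD}; see \cite[Proposition 2.2]{Duj}). So $r\in f_{\lam_0}^m(C_{f_{\lam_0}})$ for some $\lam_0\in U$ and $m\geq1$. Take a small disc $\Delta$ through $\lam_0$ with $\Delta\cap\Zz$ countable. By (G2) and Hurwitz's theorem, for large $n$ and all $z\in\Lambda_1$, the graph of $A^nz$ meets $\hat f^m(\hat C)$ at an isolated point over a fixed disc $\Delta'\Subset\Delta$.

Inside $\hat C$ over $\Delta$, consider the fibres over $\Zz$, the points that are not folds, and the intersections with $\hat f^{\pm j}(\hat C)$ for $j\geq1$. By (G1), they form countably many analytic sets of dimension at most $k-1$. Apply Lemma \ref{l_vol} to their images by $\hat f^m$, pulled back by $A^n$. We get $\lam\notin\Zz$, $z\in\Lambda_1$, and a fold $c\notin\PC$ of $f^m$ with $f^m(c)=A^nz$.

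By (G4), some branch $g$ at $c$ with values in $B$ sends the kernel to a direction with non-zero $x$-component. Replacing $c$ by $A^{l}g(c)$ with $l$ large, and $f^m$ by the corresponding iterate $F$, we get the cone condition. This condition is open. Now approximate $z$ by a point $G_w(0)$, apply Hurwitz's theorem, and push the fold through $A^nG_w$. At a new parameter $\lam_0\in\Delta$ we have $F(c)=0$, and $v(\cdot,0)\not\equiv0$ on $\Delta$.

The next steps use two remarks. First, if $q\not\equiv0$ is a germ at $0$, let $\varrho$ be the largest of the numbers $|a_1^{\alpha_1}\cdots a_k^{\alpha_k}|$ over its monomials. Then a subsequence of $\varrho^{-n}q\circ A_{\lam_0}^n$ converges to a non-zero polynomial. Second, $A_{\lam_0}^{-n}A_\lam^n\to\mathrm{Id}$ when $|\lam-\lam_0|\leq n^{-2}$.

\smallskip
\emph{Step 2: transversality in the parameter.} Near $(\lam_0,0)$ in $\Delta\times B$, the set $\{v=0\}$ is a finite branched covering of the $z$-space. Let $q$ be its discriminant and $\Pi$ the associated limit polynomial. By Lemma \ref{l_vol}, there is a point $h=G_w(0)$ with $\Pi\neq0$ on a closed ball $W$ around $h(\lam_0)$. For large $n$ in the subsequence, the covering has a holomorphic sheet $\lam=\tau(z)$ over $A^n_{\lam_0}(W)$, and $\tau-\lam_0$ is exponentially small in $n$. For $|\lam-\lam_0|\leq n^{-2}$, the point $A_\lam^nh(\lam)$ stays in $A_{\lam_0}^n(W)$. By Rouch\'e's theorem, the equation $\lam=\tau(A_\lam^nh(\lam))$ has a simple root. Push the fold through $A^nG_w$ and call this root $\lam_0$. Up to a unit, we now have $v=\lam-\tau(z)$ on $\Delta$, with $\tau(0)=\lam_0$ and $d\tau(0)\neq0$.

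\smallskip
\emph{Step 3: transversality to the $x$-axis.} Since $d\tau(0)\neq0$, the limit polynomial $\Pi$ of $\tau-\lam_0$ is non-constant of degree at most $D$. Choose $g$ with $\partial_x(\Pi\circ g)(0)\neq0$ at $\lam_0$. The equation $\lam=\tau(A_\lam^ng(0))$ has a simple root $\lam_n$, exponentially close to $\lam_0$. Along the subsequence,
\[
\varrho^{-n}\,\partial_x(v\circ A^n\circ g)(\lam_n,0)\longrightarrow-\partial_x(\Pi\circ g)(0)\neq0.
\]
It remains to push the fold through $A^ng$.
\end{proof}

\begin{prop}\label{p_blend}
The ball $U$ contains a non-empty open set $\Omega$ over which there are a thick dominated system, with limit set $\Lambda_*$, and a vertical function $v_*$ with the following properties. The zero set of $v_*$ lies in some $\hat f^m(\hat C)$. For every $\lam\in\Omega$, the first coordinate of $\Lambda_*$ covers a disc, and there is $z\in\Lambda_*$ such that $v_*(\cdot,z(\cdot))$ vanishes at $\lam$ but not identically near $\lam$. In particular, $\Omega\subset\Mis$.
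\end{prop}

\begin{proof}
\emph{Step 1: two independent relations.} Let $v$ be given by Lemma \ref{l_fold}. For large $l$, the function $v\circ G_0^l$ is vertical near $\lam_0$. Lemma \ref{l_land} gives $z\in\Lambda$ and a hypersurface $X_1\not\subset\Zz$ on which $v(G_0^lz)=0$. Since $N\geq3$, Proposition \ref{p_over} applies to $X_1$ and gives points $z_0\neq z_1$. The functions $v(G_0^lz)$ and $x(z_0)-x(z_1)$ thus have an isolated common zero in some two-dimensional slice $S$. This property survives small perturbations of the two functions.

Replace $z$ by $G_w(0)$, where $w$ is a long prefix, and push the fold through $G_0^lG_w$. As $\partial_xv$ is still non-zero, the critical values form a graph $\{x=\kappa_\lam(y)\}$ near $0$. There are coordinates $(\zeta,\eta)$ near $c$, depending holomorphically on $\lam$, such that
\[
(x-\kappa(y))\circ F=\zeta^2,\qquad y\circ F=\eta.
\]
From now on $c$ denotes their origin. Next, replace $z_i$ by $H_i(c)$, where $H_i=G_{w_i}$ and $w_0,w_1$ are long prefixes of $z_0,z_1$ of equal length. Write $H_i=(X_i,Y_i)$ as functions of $(\zeta,\eta)$. Then
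\[
t=\kappa(0)\quad\text{and}\quad s=X_0(0)-X_1(0)
\]
have an isolated common zero $\lam_0$ in $S$. By the cone condition and \eqref{eq_dom}, the numbers $b_i=\partial_\zeta X_i(0)$ are non-zero. Exchanging the indices if necessary, we assume that $\beta=(b_1/b_0)(\lam_0)$ satisfies $|\beta|\leq1$.

\smallskip
\emph{Step 2: renormalization.} Write $A=\mathrm{diag}(a_1,A')$ and choose $\sigma$ with $\|A'\|<\sigma<|a_1|$ near $\lam_0$. The two-valued inverse maps $R_i=F^{-1}\circ A^n\circ H_i$ are given by
\[
\zeta'^2=a_1^nX_i-\kappa(A'^nY_i),\qquad\eta'=A'^nY_i.
\]
Set $\zeta=a_1^nb_0\xi$ and $\eta=\sigma^n\upsilon$, and define
\[
q_i(\lam)=\frac{a_1^nX_i(0)-\kappa(A'^nY_i(0))}{a_1^{2n}b_0^2}.
\]
Taylor's formula gives, as $n\to\infty$, uniformly for bounded $(\xi,\upsilon)$ and $\lam$ near $\lam_0$,
\begin{equation}\label{eq_ren}
\xi'^2=q_i+(b_i/b_0)\,\xi+o(1),\qquad\upsilon'=o(1).
\end{equation}

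Let $\mathcal Q\subset\C^2$ be a bounded domain and $(q_0',q_1')\in\mathcal Q$. Multiply the equations $q_i(\lam)=q_i'$ by $a_1^{2n}b_0^2$. Keep the first one, and replace the second by their difference divided by $a_1^n$. The result is a uniformly small perturbation of $(-t,s)=0$. So, for large $n$, its solutions in $S$ near $\lam_0$ form a non-trivial finite branched covering of $\mathcal Q$. Consequently, in any given neighbourhood of $\lam_0$ in $U$ there is, for large $n$, a connected open set $\Omega_n$ that $(q_0,q_1)$ maps onto $\mathcal Q$.

\smallskip
\emph{Step 3: the model.} In the limit, $R_0$ is the inverse of $Q(\xi)=\xi^2-q_0$. Let $\xi_0$ be a fixed point of $Q$, with multiplier $\omega=2\xi_0$. Fix $\omega_0$ of modulus $1$, not a root of unity, and $j_0$ such that the points $\omega_0^{-j}$, $0\leq j\leq j_0$, are $|\beta|/10$-dense in the unit circle. For $\omega$ close to $\omega_0$ with $|\omega|>1$, the maps
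\[
r_0(X)=X/\omega,\qquad r_1(X)=1+\beta X/\omega
\]
satisfy $(1+|\beta|^2)/|\omega|^2>1$ and, with $\mathbb D$ the unit disc,
\begin{equation}\label{eq_cover}
\overline{\mathbb D}\subset r_0(\mathbb D)\cup\bigcup_{j\leq j_0}r_0^jr_1(\mathbb D).
\end{equation}
The parameter with multiplier $\omega_0$ is on the boundary of the Mandelbrot set. By Montel's theorem, there is a parameter $q_0^*$ arbitrarily close to it with $Q^l(0)=\xi_0$ for some $l$. The critical point is then strictly preperiodic, so $|\omega|>1$. Fix such a parameter. Fix also $\rho\geq4$ such that $r_0$ and $r_1$ map $\rho\overline{\mathbb D}$ into $\rho\mathbb D$.

For small $\eps>0$, set $\xi=\xi_0+\eps X$ and $X_*=(Q^l(0)-\xi_0)/\eps$. Here $\xi_0$, $\omega$ and $X_*$ are functions of $q_0$. Define $\mathcal Q$ by the following two conditions: $q_0$ lies in the component of $\{|X_*|<2\rho\}$ containing $q_0^*$, and
\[
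|q_1-\xi_0^2+\beta\xi_0-\omega\eps|<\eps^2.
\]
Choose $\eps$ small, then the neighbourhood of $\lam_0$ small, then $n$ large. By \eqref{eq_ren}, for $\lam\in\Omega_n$ the branches of $R_i$ near $\xi_0$ are as close as we like to $(r_i(X),0)$ on a fixed neighbourhood of the closure of
\[
B_*=\{|X|<\rho,\ \|\upsilon\|<1\}.
\]
Their images are disjoint, because those of $H_0$ and $H_1$ are.

Now pull back $x-\kappa(y)$ by $A^n\circ H_0$, and then by the $l-1$ branches of $R_0$ that follow the orbit of $Q$ backwards from $\xi_0$ to $Q(0)$. This orbit avoids $0$. After normalization we get a function $v_*$, as close as we like to $X-X_*$, whose zero set is postcritical. In particular, $v_*$ is vertical.

\smallskip
\emph{Step 4: $B_*$ meets the Julia set.} Start from any point of $J_{f_\lam}\cap B$ and apply $R_0$ repeatedly, with any choice of square roots. The orbit stays near $c$. The formulas of Step 2 give $\eta=O(\|A'\|^n)$ and $|\xi'|^2\leq C(1+|\xi|)$ along it, with $C$ independent of $n$. So the orbit reaches a fixed bounded region of the $(\xi,\upsilon)$-space. The polynomial $Q$ has no exceptional point in $\C$. Hence every point of this region has a preimage under a bounded iterate of $Q$ within $\eps/2$ of $\xi_0$. For large $n$, by \eqref{eq_ren}, an orbit of $R_0$ shadows this backward orbit and enters $B_*$.

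So $R_0$ and $R_1$ form a system. Let $p$ be the fixed point of $R_0$, with dominant eigenvalue $a$ and corresponding left eigenvector $\ell$ close to $dX$. Replace $X$ by $\lim a^{-j}\ell(R_0^j-p)$ and $\upsilon$ by $\upsilon-\upsilon(p)$. The limit is uniform with respect to small perturbations of the model, so this change of coordinates is close to the identity. By Lemma \ref{l_flat}, the system is now dominated and thick.

\smallskip
\emph{Step 5: the blender property.} Let $\mathcal V$ be the set of graphs $\{X=\varphi(\upsilon)\}$ in $B_*$ with $|\varphi(0)|\leq1$ and $\|d\varphi\|\leq1$. By compactness, \eqref{eq_cover} remains true if $\mathbb D$ is replaced by a slightly smaller disc on the right. The maps $R_0$ and $R_0^jR_1$, $j\leq j_0$, are $C^1$-close to their models. So every element of $\mathcal V$ has a preimage in $\mathcal V$ under one of these maps. By iteration, every element of $\mathcal V$ meets $\Lambda_*$.

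This applies to the level sets of $X$ over $\mathbb D$. It also applies to $\{v_*=0\}$ on the non-empty open set $\Omega=\Omega_n\cap\{|X_*|<1/2\}$. Finally, the connected set $\Omega_n$ contains parameters with $|X_*|>3\rho/2$, at which $v_*$ has no zero in $B_*$. So no function $v_*(\lam,z(\lam))$ vanishes identically.
\end{proof}

\section{Maximal bifurcations}\label{s_max}

The following criterion is of a standard kind (see \cite{AB,GTV}). We recall the argument.

\begin{lemma}\label{l_crit}
Consider a system, points $z_1,\dots,z_N\in\Lambda$, and a function $v$ whose zero set lies in $\hat f^m(\hat C)$. If the common zero set of the functions $v(\lam,z_j(\lam))$ has codimension $N$ at $\lam_0$, then $\lam_0\in\supp\mub$.
\end{lemma}

\begin{proof}
Restrict to an $N$-dimensional linear slice $S$ in which $\lam_0$ is an isolated common zero. Isolated zeros persist and supports are closed, so we may assume that the $z_j$ are periodic. As $L$ is continuous, it suffices to show that $\Tb^N$ does not vanish on any neighbourhood of $\lam_0$ in $S$.

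Let $\hat T$ be the fibred Green current. On $S\times(\P^k)^N$, let $\mathbf T$ be the product of the pull-backs of $\hat T^k$ by the $N$ projections, and let $\mathbf C$ be the fibred product of $N$ copies of $\hat C$. Up to a positive constant, $\Tb^N$ is the projection of $\mathbf T\wedge[\mathbf C]$; see \cite{BB} and \cite[Section 1]{GTV}. If it vanishes, then by invariance $\mathbf T$ has zero intersection with all the forward images of $\mathbf C$.

Let $g_j$ be the branch fixing $z_j$, for a common period, and let $\mathbf B$ be a product of small balls around the $z_j$. The sets
\[
\{(\lam,\zeta_1,\dots,\zeta_N):v(\lam,g_j^n(\zeta_j))=0\text{ for all }j\}
\]
lie in such forward images. As currents, they converge to a positive multiple of $[\{\lam_0\}\times\mathbf B]$. Since $\hat T$ has continuous potentials, we get $\mu_{f_{\lam_0}}^{\otimes N}(\mathbf B)=0$. This is impossible because the $z_j$ lie in the Julia set.
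\end{proof}

\begin{prop}\label{p_max}
The open set $\Omega$ of Proposition \ref{p_blend} is contained in $\supp\mub$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{s_sys} for the system of Proposition \ref{p_blend}. Let $X_0\subset\Omega$ be any ball. We construct connected submanifolds $X_0\supset X_1\supset\dots\supset X_N$, none contained in $\Zz$, and points $z_j\in\Lambda_*$, such that $X_j$ is a hypersurface of $X_{j-1}$ that is open in the zero set of $v_*(\lam,z_j(\lam))$. Lemma \ref{l_land} gives $X_1$ and a point $z_1$ whose itinerary contains every word.

Suppose that $X_j$ is constructed, with $1\leq j<N$. By Proposition \ref{p_over}, there are $z,z'$ such that $x(z')-x(z)$ vanishes somewhere on $X_j$, but not identically. Because of its itinerary, we can write $z_1=G_{w_n}G_0^nz^{(n)}$ with $z^{(n)}\to z$. Since $v_*(z_1)=0$ on $X_j$, formula \eqref{eq_incl} gives
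\[
v_*(G_{w_n}G_0^nz')/\gamma_{w_n,n}\longrightarrow x(z')-x(z)\quad\text{locally uniformly on }X_j.
\]
By Hurwitz's theorem, for large $n$ the left-hand side vanishes somewhere on $X_j$, but not identically. Lemma \ref{l_land} now gives $z_{j+1}$ and $X_{j+1}$.

Near a point of $X_N$, the common zero set of the $N$ functions has codimension $N$. So $X_0$ meets $\supp\mub$ by Lemma \ref{l_crit}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Clearly (a) is contained in (b). By Proposition \ref{p_three}(2), (b) is contained in $\overline\Dd$. By Propositions \ref{p_sys} and \ref{p_three}(1), $\overline\Dd$ equals (c). By Propositions \ref{p_blend} and \ref{p_max}, every neighbourhood of a point of $\Dd$ contains a non-empty open subset of $\Mis\cap\supp\mub$. So $\overline\Dd$ is contained in (a) and in $\supp\mub$. Assertion (2) is Proposition \ref{p_three}(3).
\end{proof}

\appendix
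\section{Proof of Theorem \ref{teo_gen}}

We use two results of Gorbovickis and Taflin \cite[Theorems 1.2 and 1.6]{GoT}. First, any $N$ eigenvalue functions attached to distinct cycles of periods at least $5$ are algebraically independent on $\Hh$. This gives (G3). Second, the variety of endomorphisms with marked points on distinct cycles of given exact periods is irreducible. So an algebraic condition on marked cycles fails generically as soon as it fails in one example.

Our examples are the maps
\[
f_c(z)=(z_1^d+c_1,\dots,z_k^d+c_k),
\]
with the $c_i$ large and generic, and their periodic points all of whose coordinates have the same exact period.

\begin{proof}[Proof of (G1), (G2) and (G5)]
Variations of $f$ realize all variations of its $1$-jet at a point. By Sard's theorem, the $1$-jet of a generic $f$ is transverse to the strata of given rank. The divisor $\{\jac f=0\}$ is then smooth outside a set of codimension at least $4$ in $\P^k$. So $\jac f$ is an irreducible polynomial. The generic point of a reduced ramification divisor of a finite map is a fold. The closed condition $f^n(C_f)\subset C_f$ fails for $f_c$. Finally, the exceptional set of a generic map is empty \cite{DS}. This proves (G1).

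The chosen periodic points of $f_c$ are not postcritical. Their eigenvalues are non-constant functions $m_i(c_i)$ of independent variables. This proves (G2).

For (G5), take two cycles of different periods, with eigenvalues $\rho_i$ and $\rho_i'$. We claim that any two ratios $\rho_i/\rho_j$ and $\rho'_{i'}/\rho'_{j'}$, with $i\neq j$ and $i'\neq j'$, have generically independent differentials. For $f_c$ this is clear if $\{i,j\}\neq\{i',j'\}$. Otherwise, it suffices to check that $d\log m/d\log m'$ is not constant, where $m$ and $m'$ are the multipliers of two cycles of $z^d+c$ of different periods. On the algebraic curve where both are defined, $m$ tends to infinity at infinity, so it vanishes somewhere. There $m'\neq0$, as $z^d+c$ has at most one attracting cycle. So only $d\log m$ has a pole at that point, and the claim follows.

Outside algebraic subsets, the parameters where two such ratios both have modulus $1$ thus form real submanifolds of codimension $2$. We add them to $\Zz$ to get $\Ee$. Since $J_f$ contains repelling cycles of infinitely many periods \cite{BD1}, (G5) follows.
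\end{proof}

\begin{lemma}\label{l_nodist}
A generic $f\in\Hh$ preserves no meromorphic distribution on $\P^k$ of rank $q$ with $0<q<k$.
\end{lemma}

\begin{proof}
Such a distribution is given by a section $\xi$ of $\Lambda^qT\P^k\otimes\mathcal O(-e)$ whose zeros have codimension at least $2$. Invariance gives $Df\cdot\xi=u\,\xi\circ f$, with $u$ a non-zero homogeneous polynomial of degree $(d-1)e$. Contracting $\xi$ with the volume form gives a $(k-q)$-form $\theta$ with values in $\mathcal O(k+1-e)$, and $f^*\theta=(\jac f/u)\,\theta$. So $u$ divides the irreducible polynomial $\jac f$, and $e$ is $0$ or $k+1$. The second case is impossible, since $\P^k$ has no non-zero holomorphic form of positive degree. So $\xi$ is a holomorphic $q$-vector field and $u$ is a non-zero constant.

The existence of $\xi\neq0$ and $[s:t]\in\P^1$ with $s\,Df\cdot\xi=t\,\xi\circ f$ is a Zariski closed condition on $f$, and it forces $st\neq0$. We check that it fails for $f_c$. Each polynomial component $\xi_I$ would satisfy
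\[
t\,\xi_I\circ f_c=s\,\xi_I\prod_{i\in I}d\,z_i^{d-1}.
\]
For $i\in I$, it would then vanish on all the forward images of $\{z_i=0\}$. There are infinitely many of these, so $\xi=0$.
\end{proof}

\begin{proof}[Proof of (G4)]
Let $f$ satisfy (G1), (G2) and Lemma \ref{l_nodist}, and suppose that (G4) fails for $z$, $e$, $\varphi$ and $W$. Let $q\geq1$ be the largest integer for which there are branches $g_1,\dots,g_q$ with values in $W$, defined on a ball $W_1$ centred at a point of $J_f$, such that
\[
d(\varphi\circ g_1)\wedge\dots\wedge d(\varphi\circ g_q)\not\equiv0.
\]
The preimages of $z$ are non-critical and accumulate on all of $J_f$, which lies in no analytic hypersurface. Our assumption therefore forces $q<k$. Let $E$ be the common kernel of these $q$ forms. It is a meromorphic distribution on $W_1$, which we take to be a ball in an affine chart. Fix a periodic point $y_0\in J_f\cap W_1$. By maximality of $q$,
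\begin{equation}\label{eq_inv}
g^*E=E\ \text{ near $y_0$, for every branch $g$ at $y_0$ with }g(y_0)\in W_1.
\end{equation}

We use the following consequence of the inverse branch lemma of Briend and Duval \cite{BD2}: if a segment of a complex line avoids $\PC$, then the proportion of its lifts by $f^n$ with diameter larger than a given $\delta>0$ tends to $0$.

Since $y_0\notin\PC$, almost every point $y$ has the following property: the segments joining $y_0$ to $y$, and to the preimages of $y$ in $W_1$, all avoid $\PC$. Let $g$ be a branch at such a point with $g(y)\in W_1$. Form a path $\gamma$ by following the segment $[y_0,g(y)]$ and then the lift of $[y,y_0]$ that starts at $g(y)$. Most lifts of $\gamma$ by $f^n$ are short. A definite proportion of the preimages of $g(y)$ lie near the centre of $W_1$. So some branch $h$, continued along $\gamma$, maps $\gamma$ into $W_1$.

By \eqref{eq_inv}, $h^*E=E$ along the first segment. Hence $(h\circ g)^*E$ continues the germ of $g^*E$ at $y$ along $[y,y_0]$. By \eqref{eq_inv} again, it equals $E$ at $y_0$. So the germ of $g^*E$ at $y$ is the continuation of $E$ along $[y_0,y]$, and does not depend on $g$.

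By (G1), every point of $\P^k$ has a preimage in $W_1$. Near such a preimage, $f^n$ is a finite branched covering, and we have just seen that all its sheets give the same image of $E$. These images are therefore meromorphic, and they glue to an invariant distribution on $\P^k$ of rank $k-q$. This contradicts Lemma \ref{l_nodist}.
\end{proof}

\end{document}
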